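\documentclass[a4paper,11pt]{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{titlesec}
\titleformat*{\section}{\large\bfseries}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\XX}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
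\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\setcounter{section}{-1}

\noindent{\Large\bf Pro-$p$ Iwahori-Hecke modules and infinitely\\ generated syzygies}\\[4ex]
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} Let $G$ be a split connected reductive group over a finite extension $K$ of $\Q_p$ admitting a Levi subgroup of type $A_3$. Let $H$ be its pro-$p$ Iwahori-Hecke algebra over a field of characteristic $p$ and let $\XX$ be the universal module. We construct a finitely generated $H$-module $\mathcal{M}$ for which the $G$-representation $\Tor_1^H(\XX,\mathcal{M})$ is not finitely generated. Consequently, the category of smooth $G$-representations is not locally coherent. This disproves a conjecture of Emerton, Gee and Hellmann on $\GL_d(K)$ for every $d\geq 4$ and every $K$, including the case of $\GL_4(\Q_p)$. The proof compares a complex of Hecke operators with the chain complex of a two-dimensional building and uses polynomial interpolation over a power series ring.

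\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$ and a field $k$ of characteristic $p$. Let $G$ be the group of $K$-points of a split connected reductive group, let $I\subseteq G$ be a pro-$p$ Iwahori subgroup and put $\XX=\ind_I^G(k)$. Modules over the Hecke algebra $H=\End_G(\XX)^{\mathrm{op}}$ are related to smooth $k$-linear $G$-representations by the adjoint functors
\begin{equation}\label{adjunction}
F:\Mod(H)\rightleftarrows\Rep_k^\infty(G):U,\qquad F\mathcal{M}=\XX\otimes_H\mathcal{M},\quad UV=V^I.
\end{equation}
The ring $H$ is noetherian, whereas the category on the right is generally not locally noetherian. One may still hope that it is {\it locally coherent}, meaning that finitely generated subrepresentations of finitely presented representations are finitely presented. For $G=\GL_d(K)$ this was conjectured by Emerton, Gee and Hellmann in order to formulate their categorical $p$-adic Langlands correspondence (cf.\ \cite{EGH}, Conjecture 6.1.4).\\

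The conjecture holds for $d\leq 2$, the essential case being due to Shotton (cf.\ \cite{Sho}). Timmins showed that the augmented Iwasawa algebra of $\GL_d(K)$ is not coherent for $d\geq 3$ (cf.\ \cite{Tim}). Its modules need not be smooth, however, and no case with $d\geq 3$ is decided in \cite{EGH}. Already for $d=2$ the finiteness properties of smooth representations depend strongly on $K$. They are very good if $K=\Q_p$ (cf.\ \cite{DEG}). Otherwise, supersingular representations are never finitely presented, by theorems of Schraen and Wu (cf.\ \cite{Schr} and \cite{Wu}).\\

We show that the conjecture is false for all $d\geq 4$ and all $K$. The construction is uniform in $K$ and does not use any pathology of $\GL_2(K)$. In particular, it applies to $\GL_4(\Q_p)$ and $\GL_5(\Q_p)$. Moreover, the failure occurs at the level of $I$: there are two elements of $H$ whose common kernel on $\XX$ is not finitely generated over $G$ (cf.\ Theorem \ref{main} and Corollary \ref{conjecture}). We do not decide the case $d=3$.\\

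Our result can be phrased in a setting studied by Dupr\'e and Kohlhaase. The adjunction (\ref{adjunction}) is an equivalence between projective $H$-modules and direct summands of sums of copies of $\XX$. An exact complex $Y$ of projective $H$-modules therefore lifts to a complex $FY$ which is exact on $I$-invariants, and the representation $H_1FY$ records what is lost on the way (cf.\ \cite{DK}, Corollary 2.9 and Proposition 4.3). In \cite{DK} this homology is an obstruction to a Quillen equivalence. In \S\ref{s1} we relate it to kernels of maps $\XX^a\to\XX^b$ (cf.\ Lemma \ref{tor}).\\

In \S\ref{s2} we introduce an explicit map $\delta$ from triangles to edges in the building of $\SL_4(K)$. Intersecting lattices with a hyperplane turns an element of $\ker(\delta)$ into a $1$-cycle on the building of $\SL_3(K)$, with coefficients in a space of functions on $K^4$. This building is contractible of dimension two, so that the cycle has a unique filling. If $\ker(\delta)$ is finitely generated then the coefficients of all these fillings obey a uniform bound (cf.\ Proposition \ref{uniform}), which forces some of them to be invariant under prescribed translations (cf.\ Proposition \ref{invariance}). Disproving a finiteness property through fillings which cannot be bounded is a classical method in group theory (cf.\ \cite{Bro} and \cite{BW}, for example).\\

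The functions which violate the bound are constructed in \S\ref{s3}. They come from a relation of small degree between three polynomials over $k[[Z]]$ (cf.\ Lemma \ref{syzygy}). To control them we use a variant of the valuative Schwartz-Zippel lemma from Arsovski's solution of the $p$-adic Kakeya problem (cf.\ \cite{Ars} and Lemma \ref{zippel}). In \S\ref{s4} we assemble these functions into elements of $\ker(\delta)$ and conclude that this kernel is not finitely generated (cf.\ Theorem \ref{sl4}). The shape of these elements was suggested by Lusztig's homology of the Tits building with twisted coefficients (cf.\ \cite{Lus}).\\

Finally, in \S\ref{s5} we transport matrices over the Hecke algebra of a Levi subgroup to matrices over $H$. Here we use the positive Hecke operators of Bushnell-Kutzko and Vign\'eras (cf.\ \cite{BK}, \S6, and \cite{OV}). The kernel of the new matrix surjects onto that of the old one (cf.\ Proposition \ref{levi}), and the general result follows.\\

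{\bf Notation and conventions.} We write $\oo$ for the valuation ring of $K$, $\pi$ for a uniformizer, $q$ for the cardinality of $\oo/\pi\oo$ and $\val$ for the valuation with $\val(\pi)=1$. We put $e=\val(p)$. The valuation of $\Q_p$ is $v_p$. The {\it degree} of a lattice $L=g\oo^r$ in $K^r$ is $\deg L=\val(\det g)$, so that smaller lattices have larger degree. The characteristic function of a set $S$ is $1_S$. All representations are smooth and $k$-linear.

\section{Preliminaries on finite presentations}\label{s1}

For the moment let $G$ be any locally profinite group. For a compact open subgroup $J$ we view $\ind_J^G(k)$ as the span of the functions $1_{gJ}$, with $G$ acting by left translation. A representation is {\it finitely presented} if it is the cokernel of a map between finite direct sums of representations of this form.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] If $\Rep_k^\infty(G)$ is locally coherent then any map between finitely presented representations has a finitely generated kernel.
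\item[(ii)] Let $S\to G$ be a continuous homomorphism with image $S'$, and assume $G=S'\Omega$ for a compact set $\Omega$. Then any finitely generated $G$-representation is finitely generated over $S$.
\item[(iii)] Let $S\subseteq G$ be an open subgroup and $V\in\Rep_k^\infty(S)$. If $\ind_S^G(V)$ is finitely generated then so is $V$.
\end{itemize}
\end{lem}

\begin{proof}
In (i) let $X$, $V$ and $N$ be the source, the image and the kernel of the map. By assumption $V$ is finitely presented, so that $\Hom_G(V,\cdot)$ commutes with filtered colimits. Now $V=\varinjlim X/N'$ where $N'$ runs through the finitely generated subrepresentations of $N$. Hence $X/N'\to V$ splits for some $N'$. Then $N/N'$ is a quotient of $X$, and $N$ is finitely generated.

Part (ii) holds because the $\Omega$-translates of a smooth vector form a finite set. In (iii) a finite set of generators lies in $\ind_S^G(V')$ for some finitely generated $V'\subseteq V$, and this forces $V'=V$.
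\end{proof}

Now let $G$, $I$ and $H$ be as in the introduction. By a theorem of Vign\'eras, $H$ is finite over a finitely generated central subalgebra and hence noetherian (cf.\ \cite{Vig}).

\begin{lem}\label{tor}
Let $\phi:\XX^a\to\XX^b$ be $G$-equivariant and let $\mathcal{M}$ be the cokernel of $U\phi:H^a\to H^b$. Then $\ker(\phi)$ is a finitely generated $G$-representation if and only if $\Tor_1^H(\XX,\mathcal{M})$ is.
\end{lem}

\begin{proof}
Extend $d_1=U\phi$ to a resolution $Y=(Y_\bullet,d_\bullet)$ of $\mathcal{M}$ by finitely generated free modules. The counit $FU\XX\to\XX$ is bijective (cf.\ \cite{DK}, Corollary 2.9), so that $Fd_1$ is identified with $\phi$. Thus $\Tor_1^H(\XX,\mathcal{M})=H_1FY=\ker(\phi)/\im(Fd_2)$, and $\im(Fd_2)$ is finitely generated.
\end{proof}

\section{Lattice chains and fillings}\label{s2}

Let $\mathcal{T}$ be the set of chains of lattices $L_0\supset L_1\supset L_2\supset\pi L_0$ in $K^4$ with $\deg L_i=i$. Let $\mathcal{E}$ be the set of pairs of lattices $L\supset L'$ in $K^4$ with $\deg L\in\{0,1\}$ and $\deg L'=\deg L+1$. Define an $\SL_4(K)$-equivariant map
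\begin{equation}\label{delta}
\delta:k[\mathcal{T}]\longrightarrow k[\mathcal{E}],\qquad \delta(L_0,L_1,L_2)=\sum_L(L,L_2)-(L_0,L_1),
\end{equation}
where $L$ runs through the $q$ lattices with $L_0\supsetneq L\supsetneq L_2$ and $L\neq L_1$. We put $\KK=\ker(\delta)$. Looking at the plane $L_0/L_2$ we see that
\begin{equation}\label{partition}
L_0\setminus L_1=\coprod_L\;(L\setminus L_2).
\end{equation}

Let $W=K^3$ be the hyperplane $x_4=0$ in $K^4$ and let $P$ be its stabilizer in $\SL_4(K)$. We denote by $\mathcal{X}$ the Bruhat-Tits building of $\SL(W)$. Its vertices are the homothety classes $[\Lambda]$ of lattices in $W$. The lattices representing the vertices of a chamber $C$ form a decreasing chain $(\Lambda_i)_{i\in\Z}$ with $\deg\Lambda_i=i$ and $\Lambda_{i+3}=\pi\Lambda_i$, called {\it the chain of $C$}. We orient $C$ by $([\Lambda_0],[\Lambda_1],[\Lambda_2])$. These orientations are preserved by $\GL(W)$.\\

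Let $V$ be the space of locally constant, compactly supported functions $K^4\to k$ which are invariant under multiplication by $\oo^\times$. The group $P$ acts diagonally on the spaces $\mathcal{C}_i$ of finite oriented $i$-chains of $\mathcal{X}$ with coefficients in $V$. Since $\mathcal{X}$ is contractible and of dimension two, the sequence
\begin{equation}\label{chains}
0\longrightarrow\mathcal{C}_2\stackrel{\partial}{\longrightarrow}\mathcal{C}_1\stackrel{\partial}{\longrightarrow}\mathcal{C}_0
\end{equation}
is exact. For a lattice $L$ in $K^4$ let $\overline{L}$ be the vertex $[L\cap W]$. Define $P$-equivariant maps $\theta_0:k[\mathcal{E}]\to\mathcal{C}_0$ and $\theta_1:k[\mathcal{T}]\to\mathcal{C}_1$ by
\[
\theta_0(L,L')=\overline{L}\otimes 1_{L\setminus L'}\quad\mbox{and}\quad
\theta_1(L_0,L_1,L_2)=\sum_L(\overline{L_0},\overline{L})\otimes 1_{L\setminus L_2}.
\]
The sum is as in (\ref{delta}), and the oriented edge $(\overline{L_0},\overline{L})$ is read as zero if its two vertices coincide. By (\ref{partition}) we have $\partial\theta_1=\theta_0\delta$. Thus, (\ref{chains}) provides a unique $P$-equivariant map
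\[
\theta:\KK\longrightarrow\mathcal{C}_2\qquad\mbox{with}\qquad\partial\theta=\theta_1|_\KK.
\]
We call $\theta(\zeta)$ the {\it filling} of $\zeta\in\KK$ and write $\theta(\zeta)_C\in V$ for its coefficient at a chamber $C$. The next lemma is in the spirit of the acyclicity results of Schneider and Stuhler (cf.\ \cite{SS}).

\begin{lem}\label{shells}
Let $\zeta\in\KK$ and let $C$ be a chamber with chain $(\Lambda_i)$. The function $\theta(\zeta)_C$ is constant on each of the sets $\Lambda_i\setminus\Lambda_{i+1}$.
\end{lem}

\begin{proof}
Given $w,w'\in W$ we evaluate the coefficients of $\theta(\zeta)$ at $w$ and $w'$ and subtract. This gives a finite $2$-chain $c$ with coefficients in $k$. Suppose that there is a chamber $C$ with $c_C\neq 0$ whose chain satisfies $w,w'\in\Lambda_i\setminus\Lambda_{i+1}$ for some $i$. Choose $C$ so that $i$ is minimal.

We have $\Lambda_{i+1}+\oo w=\Lambda_i=\Lambda_{i+1}+\oo w'$. Therefore, a lattice which contains $\Lambda_{i+1}$ or is contained in it contains either both of $w,w'$ or neither. Consider a term $(\overline{L_0},\overline{L})\otimes 1_{L\setminus L_2}$ in the definition of $\theta_1$ whose edge has the vertex $[\Lambda_{i+1}]$. The multiples of
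\[
L_0\cap W\supseteq L\cap W\supseteq L_2\cap W\supseteq\pi(L_0\cap W)
\]
are totally ordered by inclusion, and $\Lambda_{i+1}$ is one of them. Hence $1_{L\setminus L_2}$ has the same value at $w$ and $w'$. It follows that $\partial c$ vanishes on every edge containing $[\Lambda_{i+1}]$.

In particular, the edge joining $[\Lambda_{i+1}]$ and $[\Lambda_{i+2}]$ lies in a second chamber $C'$ with $c_{C'}\neq 0$. Its chain contains $\Lambda_{i-1}\supset\Lambda_i'\supset\Lambda_{i+1}$ with $\Lambda_i'\cap\Lambda_i=\Lambda_{i+1}$. But then $w,w'\in\Lambda_{i-1}\setminus\Lambda_i'$, contradicting the minimality of $i$.
\end{proof}

\begin{defin}
For a chamber $C$ and $h\in\Z$ let $V_C^h\subseteq V$ be the span of the functions $1_L$, where $L$ runs through the lattices in $K^4$ such that $\overline{L}$ is a vertex of $C$ and $\deg L\leq h$.
\end{defin}

\begin{prop}\label{uniform}
If $\KK$ is finitely generated over $\SL_4(K)$ then there is an integer $h$ such that $\theta(\zeta)_C\in V_C^h$ for all $\zeta\in\KK$ and all chambers $C$.
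\end{prop}

\begin{proof}
We first show that a single function $f=\theta(\zeta)_C$ lies in $V_C^h$ for large $h$. By Lemma \ref{shells} its restriction to $W$ is a finite linear combination of the functions $1_{\Lambda_i}$. Subtracting the corresponding combination of the functions $1_{\Lambda_i\oplus\oo}$ we may assume that $f$ vanishes on $W$. For large $i$ the function $f$ is invariant under translation by $\Lambda_i$. Being $\oo^\times$-invariant and compactly supported, it is then a finite linear combination of characteristic functions of open sets
\[
\Lambda_i+\oo^\times x=(\Lambda_i+\oo x)\setminus(\Lambda_i+\pi\oo x)\quad\mbox{with}\quad x\notin W.
\]
This proves our claim. Thus, the image of $\theta$ lies in the increasing union of the subspaces $\bigoplus_CV_C^h$ of $\mathcal{C}_2$. They are $P$-stable because $\SL_4(K)$ preserves degrees. If $\KK$ is finitely generated over $\SL_4(K)$ then it is finitely generated over $P$ by Lemma \ref{basic} (ii), and its image lies in one of these subspaces.
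\end{proof}

The following result makes this bound usable. Its proof relies on the equality $q=0$ in $k$.

\begin{prop}\label{invariance}
Let $C$ be a chamber with chain $(\Lambda_i)$ and let $h,\nu\in\Z$. If $f\in V_C^h$ is supported in the set $\{\val(x_4)=\nu\}$ then $f$ is invariant under translation by $\Lambda_{h-\nu}$.
\end{prop}

\begin{proof}
For $\varphi\in V$ and $\mu\in\Z$ define $\varphi_\mu:W\to k$ by $\varphi_\mu(y)=\varphi(\pi^\mu y,\pi^\mu)$. These functions determine $\varphi$ because it is $\oo^\times$-invariant and continuous. The lattices $L$ with $\overline{L}\in C$ are precisely the lattices
\[
L(m,\mu,w)=\pi^\mu(\Lambda_m+\oo\cdot(w,1))\quad\mbox{with}\quad m,\mu\in\Z,\; w\in W/\Lambda_m.
\]
The degree of $L=L(m,\mu,w)$ is $m+4\mu$. Moreover, $(1_L)_{\mu+j}$ is zero for $j<0$ and is the characteristic function of $w+\Lambda_{m-3j}$ for $j\geq 0$. Since $q=0$ in $k$ this implies
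\begin{equation}\label{reduction}
\sum_{w'\in(w+\Lambda_{m-1})/\Lambda_m}1_{L(m,\mu,w')}=1_{L(m-1,\mu,w)}-1_{L(m-4,\mu+1,w)}.
\end{equation}
Indeed, on either side the component of index $\mu$ is $1_{w+\Lambda_{m-1}}$ and all other components vanish. The lattices on the right have degree at most $m+4\mu$.

We may assume $f\neq 0$. Let $m_0$ be the least integer such that $f_\nu$ is $\Lambda_{m_0}$-invariant. By assumption $f_\mu=0$ for $\mu\neq\nu$. Write $f$ as a finite sum $\sum c(m',\mu,w)1_{L(m',\mu,w)}$ over triples with $m'+4\mu\leq h$ and $m'\leq m$, where $m\geq m_0$ is some integer. For any $\mu$ the difference
\[
f_\mu-\sum_{w\in W/\Lambda_m}c(m,\mu,w)1_{w+\Lambda_m}
\]
is $\Lambda_{m-1}$-invariant. If $m>m_0$ then so is $f_\mu$, whence $c(m,\mu,w)$ depends only on $\mu$ and $w+\Lambda_{m-1}$. Using (\ref{reduction}) we may then replace $m$ by $m-1$. By induction we may assume $m=m_0$. As $f_\nu$ is not $\Lambda_{m_0-1}$-invariant, some coefficient $c(m_0,\nu,w)$ is non-zero. Hence $m_0+3\nu\leq h-\nu$. It remains to observe that $f$ is invariant under $\pi^\nu\Lambda_{m_0}=\Lambda_{m_0+3\nu}$.
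\end{proof}

\section{Interpolation over a power series ring}\label{s3}

Let $R=k[[Z]]$ with its $Z$-adic valuation $\ord$ and put $\gamma=1+Z$. For distinct $x,y\in\Z_p$ we have $\ord(\gamma^x-\gamma^y)=p^{v_p(x-y)}$. For an integer $n\geq 0$ set
\[
\omega(n)=\sum_{j=1}^np^{v_p(j)}=n+\sum_{l\geq 1}(p^l-p^{l-1})\lfloor n/p^l\rfloor.
\]
The function $\omega$ is increasing and satisfies $\omega(a)+\omega(b)\leq\omega(a+b)$. With $\beta=1-1/p$ we have
\begin{equation}\label{omega}
\omega(n)\leq n(1+\beta\log_pn)\quad\mbox{for }n\geq 1,
\end{equation}
with equality if $n$ is a power of $p$. Any $n$ consecutive integers contain at least $\lfloor n/p^l\rfloor$ members of a given class modulo $p^l$. Therefore,
\begin{equation}\label{product}
\ord\prod_{j=j_0}^{j_0+n-1}(\gamma^x-\gamma^j)\geq\omega(n)\quad\mbox{for all }x\in\Z_p\mbox{ and }j_0\in\Z.
\end{equation}

A polynomial over $R$ is {\it primitive} if one of its coefficients is a unit. Degrees of polynomials are total degrees. The following estimate is of the kind used in \cite{Ars}. We prove it with the Newton basis underlying the $q$-Mahler expansions of \cite{Con}.

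\begin{lem}\label{zippel}
Let $\Psi\in R[u,v]$ be primitive of degree at most $D$ and let $i\geq 0$. There are $x,y\in\Z$ such that $\ord\Psi(\gamma^{p^ix},\gamma^{p^iy})\leq p^i\omega(D)$.
\end{lem}

\begin{proof}
Put $B_a(u)=\prod_{0\leq j<a}(u-\gamma^{p^ij})$. Raising the product in (\ref{product}) to the power $p^i$ gives $\ord B_a(\gamma^{p^ix})\geq p^i\omega(a)$ for all $x\in\Z$. Equality holds for $x=a$, and $B_a(\gamma^{p^ix})=0$ for $0\leq x<a$. Since $B_a$ is monic of degree $a$ we can write $\Psi=\sum_{a+b\leq D}c_{ab}B_a(u)B_b(v)$ with $c_{ab}\in R$, and some $c_{ab}$ is a unit. The minimum $\mu$ of the numbers $\ord(c_{ab})+p^i\omega(a)+p^i\omega(b)$ is therefore at most $p^i\omega(D)$.

Among the pairs attaining this minimum choose $(x,y)$ with $x+y$ minimal, and evaluate at $(\gamma^{p^ix},\gamma^{p^iy})$. The terms with $a>x$ or $b>y$ vanish, the term with $(a,b)=(x,y)$ has valuation $\mu$, and all remaining terms have larger valuation.
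\end{proof}

Given $n\geq 1$ we put $m=\lfloor n/2\rfloor$ and consider the polynomials
\[
\Pi_1=\prod_{j=0}^{n-1}(u-\gamma^j),\qquad\Pi_2=\prod_{j=0}^{n-1}(v-\gamma^j),\qquad\Pi_3=\prod_{j=-m}^{n-1-m}(u-\gamma^jv).
\]

\begin{lem}\label{syzygy}
There are $\Phi_j\in\Pi_jR[u,v]$ for $j=1,2,3$ such that $\Phi_1+\Phi_2+\Phi_3=0$ and such that $\Phi_3$ is primitive of degree at most $7n/4$.
\end{lem}

\begin{proof}
Consider the grid of the $n^2$ points $(\gamma^x,\gamma^y)$ with $0\leq x,y<n$. The number of its points at which $\Pi_3$ does not vanish is
\[
\frac{m(m+1)}{2}+\frac{(n-m-1)(n-m)}{2}\leq\frac{n^2}{4}.
\]
The polynomials of degree at most $\lfloor 3n/4\rfloor$ over $k((Z))$ form a space of dimension greater than $9n^2/32$. Hence there is such a polynomial $\Theta\neq 0$ vanishing at all of these points. We scale it so that it is a primitive element of $R[u,v]$. Then $\Phi_3=\Theta\Pi_3$ is primitive of degree at most $7n/4$ and vanishes on the entire grid. Its remainder after division by the monic polynomials $\Pi_1$ and $\Pi_2$ has degree less than $n$ in each variable and also vanishes on the grid. Thus, the remainder is zero and $\Phi_3\in\Pi_1R[u,v]+\Pi_2R[u,v]$.
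\end{proof}

We now translate this relation into a family of functions on $W$. Denote the coordinates of $W=K^3$ by $x,y,z$ and put $\epsilon_1=(1,0)$, $\epsilon_2=(0,1)$ and $\epsilon_3=(1,-1)$.

\begin{prop}\label{functions}
Let $r\geq 8$ be an integer, put $s=20r$ and $i=9r$, and let $c$ be an integer with $p^c\geq p^s(1+s)$. There are functions $f_{j,a,b}:W\to k$ for $j\in\{1,2,3\}$ and $(a,b)\in\Z^2$, almost all of them zero, with the following properties.
\begin{itemize}
\item[(i)] The function $f_{j,a,b}$ is supported in $\oo^3$, where it depends only on $z+ax+by$ modulo $p^c\oo$.
\item[(ii)] We have $\sum_jf_{j,a,b}=0$ for every $(a,b)$.
\item[(iii)] We have $\sum_{(a,b)\in\lambda}f_{j,a,b}=0$ for every $j$ and every coset $\lambda\in\Z^2/\Z\epsilon_j$.
\item[(iv)] There is a coset $\lambda_0\in\Z^2/p^i\Z^2$ such that $f=\sum_{(a,b)\in\lambda_0}f_{3,a,b}$ is not invariant under translation by $0\times 0\times p^s\oo$.
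\end{itemize}
\end{prop}

\begin{proof}
Put $n=p^s$, so that $\omega(n)=p^s(1+\beta s)\leq p^c$. The locally constant functions $\Z_p\to k$ form an $R$-module on which $\gamma^x$ acts as translation by $x\in\Z_p$. Let $g$ be the reduction modulo $p$ of the function $z\mapsto\binom{z}{\omega(n)-1}$. As $Z$ acts by the forward difference operator, the annihilator of $g$ is $Z^{\omega(n)}R$. Choose a surjective $\Z_p$-linear map $\tau:\oo\to\Z_p$. To $\Phi=\sum c_{ab}u^av^b\in R[u,v]$ we attach the function $\langle\Phi\rangle$ on $W$ which vanishes outside $\oo^3$ and is given on $\oo^3$ by
\begin{equation}\label{bracket}
\langle\Phi\rangle(x,y,z)=\sum_{a,b}(c_{ab}g)(\tau(z+ax+by))=\big(\Phi(\gamma^{\tau x},\gamma^{\tau y})g\big)(\tau z).
\end{equation}
Write the polynomials of Lemma \ref{syzygy} as $\Phi_j=\sum c_{j,a,b}u^av^b$ and set $f_{j,a,b}=\langle c_{j,a,b}u^av^b\rangle$. Property (ii) is clear, and (i) holds because $\gamma^{p^c}-1=Z^{p^c}$ annihilates $g$.

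The ring $R[u,v]$ is graded by $\Z^2/\Z\epsilon_j$, and $\Pi_j$ is homogeneous for this grading. The component of $\Phi_j$ in degree $\lambda$ is therefore divisible by $\Pi_j$. By (\ref{product}) its values at the points $(\gamma^{\tau x},\gamma^{\tau y})$ lie in $Z^{\omega(n)}R$. Now (iii) follows from (\ref{bracket}).

Finally, choose $\lambda_0$ so that $c_{3,a,b}$ is a unit for some $(a,b)\in\lambda_0$. Then $f=\langle\Phi\rangle$ with $\Phi=u^{a_0}v^{b_0}\Psi(u^{p^i},v^{p^i})$, where $0\leq a_0,b_0<p^i$ and $\Psi$ is primitive of degree at most $\frac74p^{11r}$. By Lemma \ref{zippel} and (\ref{omega}) there are $x,y\in\oo$ such that $\rho=\Phi(\gamma^{\tau x},\gamma^{\tau y})$ satisfies
\[
\ord\rho\leq\tfrac74p^s\big(1+\beta(11r+1)\big)<20r\beta p^s=\omega(n)-p^s.
\]
The strict inequality amounts to $7(1+1/\beta)<3r$, which holds since $\beta\geq 1/2$ and $r\geq 8$. Thus $(\gamma^{p^s}-1)\rho g\neq 0$. As $f(x,y,z)=(\rho g)(\tau z)$ and $\tau(p^s\oo)=p^s\Z_p$, this proves (iv).
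\end{proof}

\section{Cycles with unbounded fillings}\label{s4}

We fix $r\geq 8$, put $s=20r$ and $i=9r$, and let $c$ be the least even integer with $p^c\geq p^s(1+s)$. Thus,
\begin{equation}\label{size_c}
s\leq c\leq s+\log_p(1+s)+2.
\end{equation}
Let $f_{j,a,b}$, $\lambda_0$ and $f$ be as in Proposition \ref{functions} and put $t=ec/2$.\\

We first explain how functions on $W$ give elements of $k[\mathcal{E}]$ and $k[\mathcal{T}]$. For $w\in W$ put $\hat w=(w,\pi^{-4t})\in K^4$. Let $\Lambda\subset W$ be a lattice of degree $4t$ or $4t+1$ and let $\varphi:W\to k$ be compactly supported and $\Lambda$-invariant. We set
\[
[\Lambda;\varphi]=\sum_{w\in W/\Lambda}\varphi(w)\,(\Lambda+\oo\hat w,\;\Lambda+\pi\oo\hat w)\in k[\mathcal{E}].
\]
If $\Lambda$ has degree $4t$ and $\Lambda'\subset\Lambda$ has degree $4t+1$ we also set
\[
[\Lambda,\Lambda';\varphi]=\sum_{w\in W/\Lambda}\varphi(w)\,(\Lambda+\oo\hat w,\;\Lambda+\pi\oo\hat w,\;\Lambda'+\pi\oo\hat w)\in k[\mathcal{T}].
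\]
This is well-defined because $\pi\Lambda\subseteq\Lambda'$. For the chain indexed by $w$ the lattices $L$ in (\ref{delta}) are the lattices $\Lambda'+\oo\hat w'$ with $w'\in(w+\Lambda)/\Lambda'$. Consequently,
\begin{equation}\label{formulas}
\delta[\Lambda,\Lambda';\varphi]=[\Lambda';\varphi]-[\Lambda;\varphi]\quad\mbox{and}\quad
\theta_1[\Lambda,\Lambda';\varphi]=([\Lambda],[\Lambda'])\otimes\tilde\varphi.
\end{equation}
Here $\tilde\varphi\in V$ is the function supported in $\{\val(x_4)=-4t\}$ with $\tilde\varphi(\hat w)=\varphi(w)$ for all $w\in W$. It does not depend on $\Lambda$ or $\Lambda'$.\\

To an index $\alpha=(j,a,b)$ we attach linear forms $\xi_1,\xi_2,\xi_3$ on $W$. We let $\xi_3=z+ax+by$, and we let $(\xi_1,\xi_2)$ be $(y,x)$, $(x,y)$ or $(x,x-y)$ according as $j=1$, $2$ or $3$. Put
\[
\Lambda_\alpha(m_1,m_2,m_3)=\{w\in W\;|\;\val\xi_l(w)\geq m_l\mbox{ for }l=1,2,3\}.
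\]
This is the image of the diagonal lattice $\Lambda(m_1,m_2,m_3)=\bigoplus_l\pi^{m_l}\oo$ under an element $g_\alpha\in\GL_3(\Z)$ depending only on $\alpha$. We will use the following three observations.
\begin{itemize}
\item[(a)] For $m\geq 0$ the lattice $\Lambda_\alpha(0,0,m)$ does not depend on $j$.
\item[(b)] For $m\geq 0$ the lattice $\Lambda_\alpha(0,m,m)$ depends only on $j$ and on the class of $(a,b)$ modulo $\Z\epsilon_j$. Indeed, adding $\epsilon_j$ to $(a,b)$ adds $\xi_2$ to $\xi_3$.
\item[(c)] If $m_1,m_2\geq 0$ then $f_\alpha$ is invariant under $\Lambda_\alpha(m_1,m_2,2t)$. This is Proposition \ref{functions} (i).
\end{itemize}
Abbreviate $\Lambda_{\alpha,l}=\Lambda_\alpha(t-l,t+l,2t)$ and $\Lambda'_{\alpha,l}=\Lambda_\alpha(t-l,t+l+1,2t)$. These lattices have degree $4t$ and $4t+1$, respectively, and form a zigzag
\begin{equation}\label{zigzag}
\Lambda_{\alpha,0}\supset\Lambda'_{\alpha,0}\subset\Lambda_{\alpha,1}\supset\cdots\supset\Lambda'_{\alpha,t-1}\subset\Lambda_{\alpha,t}
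\end{equation}
from $\pi^t\Lambda_\alpha(0,0,t)$ to $\Lambda_\alpha(0,2t,2t)$. By (c) we may define
\[
\zeta_r=\sum_\alpha\sum_{l=0}^{t-1}\Big([\Lambda_{\alpha,l},\Lambda'_{\alpha,l};f_\alpha]-[\Lambda_{\alpha,l+1},\Lambda'_{\alpha,l};f_\alpha]\Big)\in k[\mathcal{T}].
\]
Let $C$ be the chamber with vertices $[\Lambda(0,0,ei-1)]$, $[\Lambda(0,0,ei)]$ and $[\Lambda(0,1,ei)]$. Choose $\alpha_0=(3,a_0,b_0)$ with $(a_0,b_0)\in\lambda_0$ and put $C_r=g_{\alpha_0}C$.

\begin{prop}\label{filling}
We have $\zeta_r\in\KK$ and $\theta(\zeta_r)_{C_r}=\pm\tilde f$.
\end{prop}

\begin{proof}
By (\ref{formulas}) we have $\delta\zeta_r=\sum_\alpha[\Lambda_{\alpha,t};f_\alpha]-\sum_\alpha[\Lambda_{\alpha,0};f_\alpha]$. The first sum vanishes by (b) and Proposition \ref{functions} (iii), the second by (a) and Proposition \ref{functions} (ii). Thus $\zeta_r\in\KK$.

In order to compute the filling consider the sector $m_1\leq m_2\leq m_3$ of the standard apartment. It contains the following closed edge path. Start at $[\oo^3]$ and follow the wall $m_1=m_2$ to $[\Lambda(0,0,t)]$. Continue along the image of (\ref{zigzag}) under $g_\alpha^{-1}$, which is independent of $\alpha$, to $[\Lambda(0,2t,2t)]$. Return to $[\oo^3]$ along the wall $m_2=m_3$. The last edge of the zigzag is traversed once in each direction. After cancelling it we are left with a simple closed polygon, because $m_2-m_1$ strictly increases along the zigzag. The path is therefore the boundary of a $2$-chain $\Delta$ which is, up to sign, the sum of the chambers inside the polygon, all oriented in the same sense. In particular, $\Delta$ is supported in the sector.

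The function $2m_3-m_1-m_2$ is at least $2t-1$ on the zigzag. On $C$ it is at most $2ei=18er$, which is less than $2t-1$ by (\ref{size_c}). Hence $C$ lies inside the polygon and has coefficient $\pm1$ in $\Delta$.

In the boundary of $\sum_\alpha g_\alpha\Delta\otimes\tilde f_\alpha$ the contributions of the two walls cancel, for the same reasons as in the first paragraph. By (\ref{formulas}) what remains is $\theta_1(\zeta_r)$. Thus,
\[
\theta(\zeta_r)=\sum_\alpha g_\alpha\Delta\otimes\tilde f_\alpha.
\]
By the Cartan decomposition distinct vertices of the sector lie in distinct $\GL_3(\oo)$-orbits. So $C_r$ occurs in $g_\alpha\Delta$ if and only if $g_\alpha C=g_{\alpha_0}C$, and then its coefficient is that of $C$ in $\Delta$. The lattices $\Lambda_\alpha(0,0,ei)$ and $\Lambda_{\alpha_0}(0,0,ei)$ coincide if and only if $(a,b)\in\lambda_0$. In that case the lattices with index $(0,0,ei-1)$ coincide as well. Those with index $(0,1,ei)$ then coincide if and only if $j=3$, since the forms $x$, $y$ and $x-y$ have distinct kernels modulo $\pi$. Altogether, $\theta(\zeta_r)_{C_r}=\pm\sum_{(a,b)\in\lambda_0}\tilde f_{3,a,b}=\pm\tilde f$.
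\end{proof}

\begin{thm}\label{sl4}
The kernel $\KK$ of the map (\ref{delta}) is not finitely generated as a representation of $\SL_4(K)$.
\end{thm}

\begin{proof}
Assume the contrary and let $h$ be as in Proposition \ref{uniform}. By Proposition \ref{filling} we have $\tilde f\in V_{C_r}^h$, and $\tilde f$ is supported in $\{\val(x_4)=-4t\}$. By Proposition \ref{invariance} the function $f$ is invariant under every lattice of degree at least $h+4t$ in the chain of $C_r$. This chain contains the lattice
\[
\pi^{e(s-i)}\Lambda_{\alpha_0}(0,0,ei)=\Lambda_{\alpha_0}(e(s-i),e(s-i),es)
\]
of degree $e(3s-2i)$. The latter contains $0\times 0\times p^s\oo$, so it does not leave $f$ invariant by Proposition \ref{functions} (iv). It follows that $e(3s-2i)<h+4t=h+2ec$. Using (\ref{size_c}) we obtain
\[
h>e\big(s-2i-2\log_p(1+s)-4\big)=e\big(2r-2\log_p(1+20r)-4\big).
\]
Since $r\geq 8$ was arbitrary, this is impossible.
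\end{proof}

\begin{rem}
The last step needs the ratio $i/s$ to stay below $1/2$. On the other hand, a relation of degree $\sigma n$ in Lemma \ref{syzygy} yields Proposition \ref{functions} (iv) for $i/s>1-1/\sigma$ and large $s$. The obvious relation $\Pi_1\Pi_3-\Pi_3\Pi_1=0$ has $\sigma=2$ and just fails to meet both requirements. This is why three directions $\epsilon_j$ are used.
\end{rem}

\section{The transfer to reductive groups}\label{s5}

We return to the group $G$ of the introduction. Fix a split maximal torus $T$ and a Borel subgroup containing it, and let $I$ be the corresponding pro-$p$ Iwahori subgroup. Let $Q=MN$ be a standard parabolic subgroup with opposite $\overline{Q}=M\overline{N}$. The group $I$ is the product, in any order, of its intersections $I_N$, $I_M$ and $I_{\overline{N}}$ with $N$, $M$ and $\overline{N}$, and $I_M$ is a pro-$p$ Iwahori subgroup of $M$. We put $\XX_M=\ind_{I_M}^M(k)$ and view $M$-representations as $\overline{Q}$-representations by inflation.

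\begin{prop}\label{levi}
For any $M$-equivariant map $\phi:\XX_M^a\to\XX_M^b$ there are a $G$-equivariant map $\phi_G:\XX^a\to\XX^b$ and a $\overline{Q}$-equivariant surjection $\ker(\phi_G)\to\ker(\phi)$.
\end{prop}

\begin{proof}
Let $M^+$ be the monoid of all $m\in M$ with $mI_Nm^{-1}\subseteq I_N$ and $m^{-1}I_{\overline{N}}m\subseteq I_{\overline{N}}$. Any compact subset of $M$ is moved into $M^+$ by a suitable central element of $M$ (cf.\ \cite{BK}, \S6). Composing $\phi$ with the action of a central element does not change its kernel. We may therefore assume that the entries of the matrix $\phi$ are linear combinations of the endomorphisms $\tau_m:1_{I_M}\mapsto 1_{I_MmI_M}$ with $m\in M^+$. Define $\phi_G$ by replacing each $\tau_m$ by the endomorphism $\tau_m^G:1_I\mapsto 1_{ImI}$ of $\XX$. For $m\in M^+$ the decomposition of $I$ gives
\begin{equation}\label{cosets}
ImI=\coprod_{m'\in I_MmI_M/I_M}I_Nm'I.
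\end{equation}

Define $\rho:\XX\to\XX_M$ by $\rho(1_{\bar nmI})=1_{mI_M}$ for $\bar n\in\overline{N}$ and $m\in M$, and by $\rho(1_{gI})=0$ for $g\notin\overline{Q}I$. This is well-defined and $\overline{Q}$-equivariant. Let $m\in M$ and let $N'\subseteq N$ be a compact open subgroup containing $mI_Nm^{-1}$. Since $N\cap\overline{Q}I=I_N$, the only coset in $N'mI$ which meets $\overline{Q}I$ is $mI$. Hence
\begin{equation}\label{section}
\rho(1_{N'mI})=1_{mI_M}.
\end{equation}
We claim that $\rho\tau_m^G=\tau_m\rho$ for $m\in M^+$. By (\ref{cosets}) and (\ref{section}) this holds on $1_I$ and hence on its $\overline{Q}$-translates. If $g\notin\overline{Q}I$ then $gImI$ does not meet $\overline{Q}I$, because
\[
\overline{Q}Im^{-1}I=\overline{Q}I_Nm^{-1}I=\overline{Q}(mI_Nm^{-1})I=\overline{Q}I.
\]
So both sides vanish on $1_{gI}$, proving the claim. In particular, $\rho$ maps $\ker(\phi_G)$ to $\ker(\phi)$.

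For a compact open subgroup $N'\subseteq N$ let $\sigma_{N'}:\XX_M\to\XX$ be the linear map with $\sigma_{N'}(1_{m_1I_M})=1_{N'm_1I}$. Suppose that $N'\supseteq m_1I_Nm_1^{-1}$. Then $1_{N'm_1I}=\sum_nnm_11_I$, where $n$ runs through $N'/m_1I_Nm_1^{-1}$. For $m\in M^+$ we deduce from (\ref{cosets}) that
\[
\tau_m^G\sigma_{N'}(1_{m_1I_M})=\sum_{m'\in I_MmI_M/I_M}1_{N'm_1m'I}=\sigma_{N'}\tau_m(1_{m_1I_M}).
\]
Given $x\in\ker(\phi)$ and a sufficiently large $N'$ we thus have $\phi_G\sigma_{N'}(x)=\sigma_{N'}\phi(x)=0$. Moreover, $\rho\sigma_{N'}(x)=x$ by (\ref{section}). This proves the surjectivity.
\end{proof}

\begin{thm}\label{main}
Let $K$ be any finite extension of $\Q_p$ and let $k$ be any field of characteristic $p$. Assume that $G$ has a standard Levi subgroup $M$ whose root system is of type $A_3$.
\begin{itemize}
\item[(i)] There is a $G$-equivariant map $\XX\to\XX^2$ whose kernel is not finitely generated.
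\item[(ii)] There is an $H$-module $\mathcal{M}$ with two generators and one relation such that the $G$-representation $\Tor_1^H(\XX,\mathcal{M})$ is not finitely generated.
\item[(iii)] The category $\Rep_k^\infty(G)$ is not locally coherent.
\end{itemize}
\end{thm}

\begin{proof}
The simply connected cover of the derived group gives a homomorphism $\SL_4(K)\to M$. The product $M^\circ$ of its image with $T(\oo)$ is an open subgroup of $M$. It acts on the building of $\SL_4(K)$ preserving the types of vertices, and the stabilizers of facets in $M^\circ$ are the parahoric subgroups of $M$ (cf.\ \cite{Tit}). We take the type of a vertex to be the degree modulo $4$ of a lattice representing it. Then $\mathcal{T}$ is the set of triangles of type $\{0,1,2\}$ and $\mathcal{E}$ is the set of edges of type $\{0,1\}$ or $\{1,2\}$. The map $\delta$ is defined in terms of types and incidence, hence is $M^\circ$-equivariant. By compact induction we get a map
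\[
\ind_{J}^M(k)\longrightarrow\ind_{J'}^M(k)\oplus\ind_{J''}^M(k)
\]
with kernel $\ind_{M^\circ}^M(\KK)$, where $J$, $J'$ and $J''$ are parahoric subgroups containing $I_M$. This kernel is not finitely generated, by Theorem \ref{sl4} and Lemma \ref{basic} (ii) and (iii). The source is a quotient of $\XX_M$ and the target embeds into $\XX_M^2$. The resulting map $\phi:\XX_M\to\XX_M^2$ has a kernel which surjects onto $\ind_{M^\circ}^M(\KK)$ and so is not finitely generated either.

Let $\phi_G$ be as in Proposition \ref{levi}. If $\ker(\phi_G)$ were finitely generated over $G$ then it would be so over $\overline{Q}$ by Lemma \ref{basic} (ii), and $\ker(\phi)$ would be finitely generated over $M$. This proves (i). Parts (ii) and (iii) follow from Lemma \ref{tor} and Lemma \ref{basic} (i), respectively.
\end{proof}

The theorem applies to $\GL_d(K)$, $\SL_d(K)$ and $\mathrm{PGL}_d(K)$ for $d\geq 4$. To compare it with \cite{EGH} let $\mathcal{O}$ be the valuation ring of a finite extension of $\Q_p$. The category $\mathrm{sm.}\,G$ considered there consists of the $\mathcal{O}$-linear $G$-representations in which every vector has an open stabilizer and is killed by a power of $p$.

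\begin{cor}\label{conjecture}
If $d\geq 4$ then $\mathrm{sm.}\,\GL_d(K)$ is not locally coherent, for any $K$ and any $\mathcal{O}$. Thus, Conjecture 6.1.4 of \cite{EGH} is false in all these cases.
\end{cor}

\begin{proof}
Let $k$ be the residue field of $\mathcal{O}$. On $\mathrm{sm.}\,G$ the object $\XX$ represents the functor of $I$-invariant vectors killed by the maximal ideal of $\mathcal{O}$. This functor commutes with filtered colimits, so that $\XX$ is finitely presented in $\mathrm{sm.}\,G$. The proof of Lemma \ref{basic} (i) applies to this category as well, and we conclude by Theorem \ref{main} (i).
\end{proof}

\begin{rem}
Suppose in addition that $I$ is torsion free. By a theorem of Schneider, $\XX$ is then a compact generator of the derived category $D(G)$ of $\Rep_k^\infty(G)$, which is equivalent to the derived category of a differential graded Hecke algebra (cf.\ \cite{Sch}). The cone of the map in Theorem \ref{main} (i) is compact. Its kernel $X$ has countable dimension, hence is the union of a strictly increasing sequence of subrepresentations $X_n$. The map $X\to\bigoplus_nX/X_n$ does not factor through a finite sum, so that $X$ is not compact. Therefore, the standard $t$-structure of $D(G)$ does not restrict to the subcategory of compact objects.
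\end{rem}

\begin{rem}
For $\SL_3(K)$ a hyperplane has a tree as its building. There are then no $2$-chains, and the method of \S\ref{s2} gives no information. Whether $\Rep_k^\infty(\GL_3(K))$ is locally coherent remains open.
\end{rem}

\end{document}
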